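\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cH}{\mathcal H}\newcommand{\cV}{\mathcal V}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cX}{\mathcal X}\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathscr F}\newcommand{\cD}{\mathscr D}\newcommand{\cC}{\mathscr C}
\newcommand{\E}{\mathbb E}\newcommand{\scp}[1]{\langle #1\rangle}
\DeclareMathOperator{\range}{range}\DeclareMathOperator{\dist}{dist}

\title{Sharp response exponents and the failure of linear response\\ for dissipative SPDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
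Linear response is shown to fail for the 2D stochastic Navier--Stokes equation and for the stochastic two--layer quasi--geostrophic model in regimes where the invariant measure is unique and the semigroup has a spectral gap, uniformly in the perturbation. The failure occurs for smooth observables of finitely many Fourier modes and for forcings consisting of one mode. It follows from an exact description of the response for a class of dissipative SPDEs with degenerate additive noise. If $p_*$ denotes the positive zero of the moment Lyapunov exponent, averages of smooth observables have Taylor expansions in the forcing amplitude $a$ up to any order below $p_*$, while for generic forcings suitable averages equal $|a|^{p_*+o(1)}$. For the Navier--Stokes equation with white noise on a single mode outside the lowest shell, $p_*$ depends continuously on the viscosity and takes every value in $(0,\infty)$. For the two--layer model every exponent occurs with noise on the top layer and a perturbation of the bottom layer.
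\end{abstract}

\section{Introduction}

In this work we ask whether the statistics of a randomly forced, exponentially mixing fluid model must depend differentiably on a deterministic forcing. Let $\mu_a$ be the invariant measure when the forcing is perturbed by $af$. One speaks of \emph{linear response} if $a\mapsto\scp{\varphi,\mu_a}$ is differentiable for reasonable observables $\varphi$, and of \emph{fractional response} if it is H\"older continuous. Linear response is the assumption behind attempts to predict a perturbed climate from the unperturbed one.

For deterministic systems linear response holds under uniform hyperbolicity \cite{Ru} and may fail otherwise \cite{Ba}. Noise is usually expected to remove the difficulty. Hairer and Majda \cite{HMaj} derived linear response from a spectral gap in a weighted $C^1$ norm. For the 2D Navier--Stokes equation such a gap is known when the forced wave vectors generate $\mathbb Z^2$ and do not all have the same length \cite{HM06,HM08}. Gaps in H\"older norms are much easier to obtain \cite{HMS}, but the argument of \cite{HMaj} cannot use them. Carigi, Kuna and Br\"ocker \cite{CKB} showed that a H\"older gap does give linear response if $f$ lies in the range of the noise covariance. For other forcings, notably those on the bottom layer of the two--layer quasi--geostrophic (2LQG) model, they obtained fractional response only. This leaves open whether a spectral gap always yields linear response for these models, at least for smooth observables.

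We show that it does not, and we determine the exponent that takes the place of one. To our knowledge this is the first failure of linear response established for a stochastic fluid PDE with a spectral gap. The mechanism is as follows. The unperturbed flow is stable on average, but rare excursions of the noise destabilise it. An excursion long enough to amplify a perturbation from size $|a|$ to size one has probability about $|a|^{p_*}$. If $p_*<1$, these bursts dominate the response.

This mechanism is known in finite dimensions. It underlies the power law tails of Kesten and Goldie \cite{Ke,Go} and the theory of moment Lyapunov exponents \cite{Ar,BS}. Ashwin and Stone \cite{AS} found related scaling laws in a drift--diffusion model of a noisy blowout bifurcation. For affine iterated function systems on the line, Fu \cite{Fu} proved differentiability under a moment condition and constructed observables for which it fails. For fluids with the kind of noise considered here, Hairer and Stacy \cite{HS} (Galerkin truncations) and Liu, Liu and Shi \cite{LLS} (the full equation) recently proved that the invariant measure is not unique at small viscosity. Our results concern the regime where it is unique.

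\subsection{Overview of the results}

In Section~\ref{sec:method} we consider
\begin{equation}\label{eq:spde}
dX+\big(AX+B(X,X)\big)\,dt=(g+af)\,dt+\sigma\,dW,
\end{equation}
where the noise and the mean force $g$ act in a finite dimensional space $\cH_0$ on which $B$ vanishes. For $a=0$ the equation has an Ornstein--Uhlenbeck solution $Z$ in $\cH_0$. Let $\Lambda(p)$ be the growth rate of the $p$-th moment of the linearisation along $Z$, and let $p_*=\sup\{p>0:\Lambda(p)<0\}$. In Section~\ref{sec:response} we prove the following when $p_*>0$.
\begin{description}
\item[(Spectral gap, Theorem~\ref{thm:gap})] For small $|a|$ the invariant measure $\mu_a$ is unique, and the semigroup has a spectral gap in a H\"older norm, uniformly in $a$.
\item[(Response below $p_*$, Theorem~\ref{thm:taylor})] For smooth $\varphi$ and every $p<p_*$, the average $\scp{\varphi,\mu_a}$ is a polynomial in $a$ up to $O(|a|^p)$. In particular linear response holds if $p_*>1$.
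\item[(Sharpness, Theorem~\ref{thm:sharp})] If $p_*<\infty$ and a non-degeneracy condition holds, then for all $f$ outside a proper closed subspace there is a smooth bounded observable of finitely many modes with
\[
\scp{\varphi,\mu_a}-\scp{\varphi,\mu_0}=|a|^{p_*+o(1)}\qquad(a\to0).
\]
In particular linear response fails if $p_*<1$.
\end{description}
Section~\ref{sec:NS} applies this to the Navier--Stokes equation whenever the forced wave vectors are collinear or of equal length. If their common length is one, then $p_*=\infty$. If it exceeds one, then \emph{every $p_*\in(0,\infty)$ occurs as the viscosity varies} (Theorem~\ref{thm:NS}). Section~\ref{sec:QG} treats the 2LQG model with zonal noise on the top layer. There \emph{every exponent occurs for forcings on the bottom layer}, whatever the viscosity, friction and rotation (Theorem~\ref{thm:QG}).

Some degeneracy of the noise is unavoidable in such results, by \cite{HMaj,HM08}. We do not treat noise generating a proper sublattice of rank two with modes of different lengths, nor the regime $p_*=0$, and we do not decide differentiability at $p_*=1$.

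The main difficulty is that the linearisation is infinite dimensional, reducible and preserves no obvious cone, so that the usual spectral theory of the projective process is not at our disposal. We work instead with a possibly degenerate eigenfunction and its null spaces. Homogeneous eigenfunctions of this kind are used in \cite{GL} for random matrices and in \cite{BBP} for Lagrangian flows. Their construction below follows Bonsall \cite{Bo}, and the drift function of Section~\ref{sec:moments} is adapted from \cite{HMS}.

\section{General methodology}\label{sec:method}

\subsection{Setting and a priori estimates}

Let $(\cH,|\cdot|)$ and $(\cV,\|\cdot\|)$ be real separable Hilbert spaces, with $\cV$ compactly and densely embedded in $\cH$ and $\|x\|^2\ge\lambda|x|^2$, $\lambda>0$. In \eqref{eq:spde} we take $f\in\cH$, $|a|\le1$, $\sigma>0$, and a Wiener process $W$ with covariance $Q\neq0$.

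\paragraph{Assumption S}
\begin{itemize}
\item[S1] $A=A_0+A_1$, where $A_0$ is self-adjoint with $\scp{A_0x,x}=\|x\|^2$, and $A_1$ is bounded and skew-adjoint on $\cH$.
\item[S2] $B:\cV\times\cV\to\cV'$ is bilinear and symmetric, $\scp{B(x,x),x}=0$, and $\|B(x,x)\|_{\cV'}\le k_0|x|\|x\|$.
\item[S3] $g\in\range Q$, and the smallest $A$-invariant subspace $\cH_0\subset D(A)$ containing $\range Q$ is finite dimensional. For $z\in\cH_0$ the operator $B(z,\cdot):\cV\to\cH$ is bounded, and $|\scp{B(x,x),z}|\le k_1|z||x|^2$.
\item[S4] There are an orthonormal eigenbasis $(e_j)$ of $A_0$ and a space $\cK\supset\cH_0$, the closed span of some of the $e_j$, which is invariant under $e^{-tA}$ and satisfies $B(\cH_0,\cK\cap\cV)=0$.
\end{itemize}
In the applications $\cK$ is typically the space of zonal flows. Let $\Pi$ be the orthogonal projection onto $\cK^\perp$. Let $P_n$ project onto $e_1,\dots,e_n$, ordered by increasing eigenvalues $\lambda_j$. Constants never depend on $a$.

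Let $Z$ solve $dZ+AZ\,dt=g\,dt+\sigma\,dW$ in $\cH_0$, and let $\gamma$ be its Gaussian invariant measure. Then $X=Z+w$ solves \eqref{eq:spde} if and only if
\begin{equation}\label{eq:w}
w'+Aw+2B(Z,w)+B(w,w)=af.
\end{equation}
The usual Galerkin argument solves \eqref{eq:w} pathwise and uniquely in $\cX=C([0,T];\cH)\cap L^2(0,T;\cV)$. Let $J_t$ be the solution operator of $y'+Ay+2B(Z,y)=0$. Note that $J_t=e^{-tA}$ on $\cK$.

\paragraph{Pathwise estimates}
Polarising S2 and S3 gives $2\scp{B(x,y),y}=-\scp{B(y,y),x}$ and
\[
\|B(x,y)\|_{\cV'}\le C(|x|\|y\|+|y|\|x\|),\qquad \|B(z,y)\|_{\cV'}\le C|z||y|\quad(z\in\cH_0).
\]
The energy identity for \eqref{eq:w} therefore yields
\begin{equation}\label{eq:energy}
\tfrac{d}{dt}|w|\le(k_1|Z|-\lambda)|w|+|a||f|,
\end{equation}
and the same holds for $J_tw$ without the last term.

Put $G_T=\exp(k_1\int_0^T|Z|\,dt+\sup_{[0,T]}|Z|)$. A solution of the linearised equation with source $h$ satisfies $\|y\|_\cX\le CG_T(|y_0|+\|h\|_{L^2\cV'})$, again by the energy identity. Let $\xi$ and $\cB(x,y)$ be the solutions with zero initial value and sources $f$ and $-B(x,y)$. Then
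\begin{equation}\label{eq:duhamel}
\begin{gathered}
w=Jw_0+a\xi+\cB(w,w),\\
\|w\|_\cX\le C_TG_T(|w_0|+|a|),\qquad \|\cB(x,y)\|_\cX\le C_TG_T\|x\|_\cX\|y\|_\cX .
\end{gathered}
\end{equation}
In particular
\begin{equation}\label{eq:remainder}
|w_T-J_Tw_0-a\xi_T|\le C_TG_T^3(|w_0|+|a|)^2.
\end{equation}
The same linear estimate gives, for two paths $Z,\tilde Z$ and for $T\ge1$,
\begin{align}
\|J_T-\tilde J_T\|+|\xi_T-\tilde\xi_T|&\le C_TG_T\tilde G_T\sup_{[0,T]}|Z-\tilde Z|,\label{eq:path}\\
\|J_T(1-P_n)\|&\le C_TG_T^2\lambda_n^{-1/2}.\label{eq:high}
\end{align}
For \eqref{eq:high}, compare with $e^{-tA_0}(1-P_n)w$, whose norm in $L^2(0,T;\cH)$ is at most $\lambda_n^{-1/2}|w|$.

Finally, $J_T$ has dense range. Indeed, the time-reversed adjoint equation has the form $y'+A_0y=h$ with $|h|\le C\|y\|$, and such equations have the backward uniqueness property \cite{LM}.

\paragraph{Probabilistic estimates}
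Write $\E_z$ when $Z_0=z$, and let $Z^0$ start from $0$, so that $|Z_t|\le e^{-\lambda t}|z|+|Z^0_t|$. We use the weight $U(z)=e^{\kappa|z|}$. Given $c$, Gaussian integrability shows that for all large $\kappa$ and all $T\ge1$
\begin{equation}\label{eq:weight}
\E_z[G_T^c\,U(Z_T)]\le C_TU(z)^\vartheta,\qquad \sup_{t\ge0}\E_zU(Z_t)\le CU(z),
\end{equation}
where $\vartheta=(1+e^{-\lambda})/2<1$. We always take $\kappa$ large enough for the finitely many powers $c$ in use.

It\^o's formula and the exponential martingale inequality \cite[Lemma~5.1]{HM08} give $\E|X_t|^2\le e^{-\lambda t}|x|^2+C$ and, for $\eta\le\eta_0$,
\begin{equation}\label{eq:exp}
\E\exp\Big(\eta\int_0^t\|X\|^2ds\Big)\le e^{\eta(|x|^2+Ct)},\qquad \E\,e^{\eta|X_t|^2}\le C\exp(\eta e^{-ct}|x|^2).
\end{equation}
By the Krylov--Bogoliubov argument, the Markov process $(Z,w)$ has an invariant measure $\pi_a$. Under it, $Z$ has law $\gamma$ and the law $\mu_a$ of $Z+w$ is invariant for \eqref{eq:spde}. By \eqref{eq:exp}, every invariant measure of \eqref{eq:spde} integrates $e^{\eta_0|x|^2}$, uniformly in $a$.

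A \emph{controlled path} is an $H^1$ path $\zeta$ in $\cH_0$ with $\zeta'+A\zeta\in\range Q$. A \emph{loop} is a controlled path vanishing at both ends. By S3 and Kalman's criterion, any two points are joined in any time by a controlled path depending linearly on them. By the Cameron--Martin theorem, the support of the law of $Z$ started at $z$ is the closure of the controlled paths from $z$, \emph{whatever $g$ and $\sigma$}. Moreover, for $|z|\le R$, $\varepsilon\le 1$ and $T>1$, the event
\begin{equation}\label{eq:steer}
|Z|\le C_R\ \text{ on }[0,1],\qquad |Z|\le\varepsilon\ \text{ on }[1,T]
\end{equation}
has probability at least $c(R,\varepsilon,T)>0$. If $\varepsilon\le\lambda/2k_1$, then on this event \eqref{eq:energy} gives $\|J_T\|\le C_Re^{-\lambda T/2}$ and $|w_T|\le C_R(e^{-\lambda T/2}|w_0|+|a|)$, with $C_R$ independent of $T$.

\subsection{Moment Lyapunov exponents}

\begin{definition}
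For $p\ge0$, let $\Lambda(p)$ be the infimum of those $\theta$ for which there are $C,\kappa$ such that $\E_z|J_tw|^p\le Ce^{\kappa|z|+\theta t}|w|^p$ for all $z,w,t$. The \emph{response exponent} is $p_*=\sup\{p>0:\Lambda(p)<0\}$, with $\sup\emptyset=0$.
\end{definition}

We have $\Lambda(p)<\infty$ by \eqref{eq:energy} and by \eqref{eq:exp} applied to $Z^0$. Taking $w\in\cH_0$ shows $\Lambda(p)>-\infty$. By H\"older's inequality $\Lambda$ is convex, hence continuous on $(0,\infty)$, and $\Lambda(0)=0$. H\"older's inequality with an exponent close to one then shows that, for $p>0$, $\theta>\Lambda(p)$ and all large $\kappa$,
\begin{equation}\label{eq:growth}
\E_z[U(Z_t)|J_tw|^p]\le Ce^{\theta t}U(z)|w|^p,\qquad t\ge1 .
\end{equation}

For $p>0$ let $\cC_p$ be the cone of measurable $F:\cH_0\times\cH\to[0,\infty)$ such that $F(z,tw)=|t|^pF(z,w)$, the function $F(z,\cdot)^{1/(p\vee1)}$ is subadditive, and
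\[
\|F\|_U:=\sup_{z,\,|w|\le1}|F(z,w)|/U(z)<\infty .
\]
It contains $F_0=U(z)|w|^p$. Consider the semigroup $\cL_tF(z,w)=\E_zF(Z_t,J_tw)$. For $t\ge1$ it preserves $\cC_p$, by Minkowski's inequality and \eqref{eq:weight}. Let $\mathbb B$ be the unit ball of $\cH$ with its weak topology, which is compact.

\begin{lemma}\label{lem:compact}
Fix $t\ge1$ and let $(p,g,\sigma)$ range over a compact set with $p,\sigma>0$. The functions $U^{-1}\cL_tF$ with $F\in\cC_p$, $\|F\|_U\le1$, are equicontinuous on $\cH_0\times\mathbb B$ and tend to zero uniformly as $|z|\to\infty$. If $F$ is continuous, then $\cL_tF$ depends continuously on $(g,\sigma)$ in $\|\cdot\|_U$.
\end{lemma}
\begin{proof}
The decay follows from \eqref{eq:weight}. Subadditivity gives
\[
|F(z,x)-F(z,y)|\le CU(z)(|x|+|y|)^{p-p\wedge1}|x-y|^{p\wedge1}.
\]
Together with \eqref{eq:high}, this allows us to replace $w$ by $P_nw$ up to a uniformly small error, and yields equicontinuity in $w$.

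Next, let $\zeta$ be a controlled path from $z'-z$ to $0$ on $[0,1]$, linear in $z'-z$ and extended by zero. By Girsanov's theorem $\cL_tF(z',w)=\E_z[\rho\,F(Z_t,\tilde J_tw)]$, where $\tilde J$ is computed along $Z+\zeta$ and $\|\rho-1\|_{L^2}\le C|z-z'|$ for $|z-z'|\le1$. Equicontinuity in $z$ now follows from \eqref{eq:path}.

For the last claim, \eqref{eq:path} and dominated convergence give pointwise continuity in $(g,\sigma)$. The first claim makes it uniform.
\end{proof}

\begin{proposition}\label{prop:eigen}
For each $p>0$ there is $\Psi_p\in\cC_p$, continuous on $\cH_0\times\mathbb B$, with $\|\Psi_p\|_U=1$ and $\cL_t\Psi_p=e^{\Lambda(p)t}\Psi_p$ for all $t\ge0$.
\end{proposition}
\begin{proof}
The sequence $\|\cL_nF_0\|_U$ is submultiplicative. Let $r=\lim\|\cL_nF_0\|_U^{1/n}$. By the definition of $\Lambda$, and \eqref{eq:weight} for non-integer times, $r\ge e^{\Lambda(p)}$.

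For $s>r$ put $R_s=\sum_{n\ge0}s^{-n}\cL_nF_0$, so that $R_s=F_0+s^{-1}\cL_1R_s$. If $R_s\le CF_0$, then $\cL_1R_s\le s(1-1/C)R_s$, and hence $r\le s(1-1/C)$. It follows that $\|R_s\|_U\to\infty$ as $s\downarrow r$. By Lemma~\ref{lem:compact}, a subsequence of $R_s/\|R_s\|_U$ converges in norm to some $\Psi\in\cC_p$ of norm one with $\cL_1\Psi=r\Psi$. Applying \eqref{eq:growth} at a point where $\Psi>0$ gives $r\le e^{\Lambda(p)}$.

The function $\int_0^1r^{-t}\cL_t\Psi\,dt$ is an eigenfunction for all $t$. It is not zero, since $\cL_t\Psi\to\Psi$ pointwise as $t\to0$. It is continuous by Lemma~\ref{lem:compact}. We normalise it to obtain $\Psi_p$.
\end{proof}

Write $\Psi=\Psi_p$. The sets $N(z)=\{w:\Psi(z,w)=0\}$ are closed subspaces, and $\Psi(z,\cdot)$ is invariant under translation by $N(z)$. The eigenvalue equation, continuity and the description of the support give
\begin{equation}\label{eq:null}
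J_tN(\zeta_0)\subset N(\zeta_t)\quad\text{along every uniform limit $\zeta$ of controlled paths.}
\end{equation}
Thus $J_tN(z)\subset N(Z_t)$ almost surely for \emph{all} values of $(g,\sigma)$, not only those defining $\Psi$.

Put $F_N(z,w)=U(z)\dist(w,N(z))^p$. This function is lower semicontinuous by the weak continuity of $\Psi$. It lies in $\cC_p$, and $\Psi\le F_N\le F_0$.

\begin{lemma}\label{lem:ehrling}
With $\Psi$ fixed, $\cL_1F_N\le\frac12F_N+C\Psi$ for all $(g,\sigma)$ in any compact set.
\end{lemma}
\begin{proof}
We first show $\cL_1F_N\le\frac12U+C\Psi$ on $\cH_0\times\mathbb B$. Otherwise there are parameters and points $(z_n,w_n)$ violating this with $C=n$. By Lemma~\ref{lem:compact} the $z_n$ are bounded, and any limit point $(z,w)$ satisfies $\Psi(z,w)=0$. By \eqref{eq:null}, $\cL_1F_N(z,w)=0$ for all parameters, which contradicts equicontinuity.

By homogeneity, $\cL_1F_N\le\frac12F_0+C\Psi$. Both $\cL_1F_N$ and $\Psi$ are invariant under translation by $N(z)$, so we may minimise over $w+N(z)$.
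\end{proof}

\subsection{The response exponent}

We need to know that $p_*$ cannot jump when the parameters vary. The key point is that $\Lambda$ cannot vanish on an interval.

\begin{lemma}\label{lem:strict}
If $p>0$ and $\Lambda(p)=0$, then $\Lambda(2p)>0$.
\end{lemma}
\begin{proof}
Choose $(z,w)$ with $\Psi(z,w)=1$. Then $M_n=\Psi(Z_n,J_nw)$ is a martingale of mean one. By Lemma~\ref{lem:ehrling}, the variables $Y_n=F_N(Z_n,J_nw)$ satisfy $\E Y_n\le C_1$ for all $n$. Hence the event $E_n=\{Y_n\le2C_1M_n,\ M_n>0\}$ satisfies $\E[M_n;E_n]\ge\frac12$.

The eigenvalue equation and \eqref{eq:weight} give $\Psi\le CU^\vartheta|w|^p$, hence $\Psi\le CU^{\vartheta-1}F_N$. So on $E_n$ the variable $|Z_n|$ is bounded by a fixed $R$, and $\dist(J_nw,N(Z_n))^p\le2C_1M_n$. By \eqref{eq:null} and \eqref{eq:steer} there is an integer $\tau$ such that, on $E_n$, the ratio $x=M_{n+\tau}/M_n$ is at most $\frac12$ with conditional probability at least $c>0$. Since $x$ has conditional mean one,
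\[
\E[M_{n+\tau}\log M_{n+\tau}]-\E[M_n\log M_n]=\E[M_n(x\log x-x+1)]\ge c'>0 .
\]
Jensen's inequality for the probability measure $M_{n\tau}\,d\mathbb P$ gives $\E M_{n\tau}^2\ge e^{c'n}$. As $M_n^2\le U(Z_n)^2|J_nw|^{2p}$, the claim follows from \eqref{eq:growth}.
\end{proof}

We call $\bar z\in\cH_0$ \emph{unstable} if $-A-2B(\bar z,\cdot)$ has an eigenvalue with positive real part.

\begin{proposition}\label{prop:exponent}
Under Assumption S the following hold.
\begin{enumerate}
\item $\Lambda<0$ on $(0,p_*)$ and $\Lambda>0$ on $(p_*,\infty)$.
\item $p_*$ is a continuous function of $(g,\sigma)\in\range Q\times(0,\infty)$ with values in $[0,\infty]$.
\item If $g=0$, then $p_*\to\infty$ as $\sigma\to0$.
\item Suppose $\bar z$ is unstable and $A\bar z\in\range Q$. Then $p_*<\infty$ for all $(g,\sigma)$, and every value in $(0,\infty)$ is attained.
\end{enumerate}
\end{proposition}
\begin{proof}
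(1) follows from convexity and Lemma~\ref{lem:strict}.

(2) By (1) it suffices to show that, for fixed $p$, the conditions $\Lambda(p)<0$ and $\Lambda(p)>0$ are open. Primes denote nearby parameters. If $\Lambda(p)<0$, then $\|\cL_TF_0\|_U<1$ for some $T$ by \eqref{eq:growth}. This persists by Lemma~\ref{lem:compact}, and it implies $\Lambda'(p)<0$.

Let now $r=e^{\Lambda(p)}>1$. Choose $\delta<1$ with $r'=r-\delta C>1$, where $C$ is the constant of Lemma~\ref{lem:ehrling}. For nearby parameters $|\cL'_1\Psi-r\Psi|\le\frac\delta2F_0$. By translation invariance, $F_0$ may be replaced here by $F_N$. Therefore
\[
\cL_1'(\Psi-\delta F_N)\ge r'\Psi-\delta F_N\ge r'(\Psi-\delta F_N).
\]
Since $\|\Psi\|_U=1$, the function $\Psi-\delta F_N$ is positive somewhere. At such a point $\cL'_n\Psi$ grows exponentially, so $\Lambda'(p)>0$.

(3) Here $Z^0=\sigma Y$ with $Y$ independent of $\sigma$, and $pk_1|Z^0|\le\sigma(\|Y\|^2+C)$. By \eqref{eq:energy}, and \eqref{eq:exp} applied to $Y$, we get $\Lambda(p)\le-\lambda p+C\sigma$ for small $\sigma$.

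(4) The semigroup $S_t$ of the linearisation at $\bar z$ is compact. Split $x=x_u+x_s$ according to whether the real part of the spectrum is positive or not. For large $T$, every operator close enough to $S_T$ maps the cone $\{|x_s|\le|x_u|\}$ into itself and at least doubles $|x_u|$ there. By \eqref{eq:path}, there is $\delta>0$ such that this applies to $J_T$ whenever $|Z-\bar z|\le2\delta$ on $[0,T]$.

Suppose $|Z_0-\bar z|\le\delta$. The path $\bar z+e^{-tA}(Z_0-\bar z)$ is controlled, and $Z$ stays within $(1-e^{-\lambda T})\delta$ of it on $[0,T]$ with a probability $c>0$ that does not depend on $Z_0$. On this event $|Z_T-\bar z|\le\delta$ again. Iterating, we obtain $T\Lambda(p)\ge p\log2+\log c$, so $p_*\le\log_2(1/c)<\infty$. If $g=A\bar z$, then $c\to1$ as $\sigma\to0$, so $p_*\to0$. We conclude by (2) and (3).
\end{proof}

\section{Response for SPDEs}\label{sec:response}

Assumption S is in force and $(g,\sigma)$ is fixed. Unless an initial condition is specified, $(Z,w)$ is stationary with law $\pi_a$.

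Let $Y$ be $w$ or an orthogonal projection of $w$, and let $\Theta\ge0$ have all moments bounded uniformly in $a$. H\"older's inequality gives
\begin{equation}\label{eq:holder}
\E[\Theta|Y|^q]\le C\big(\E(|Y|\wedge1)^{q'}\big)^{1/r}\qquad\text{if }r>1\text{ and }qr\ge q'.
\end{equation}

\subsection{Moment bounds}\label{sec:moments}

\begin{proposition}\label{prop:moment}
Let $p>0$. There is a projection $P=\Pi P_n$, which can be taken to be zero if $p<p_*$, such that for every $s\in(0,1)$ and small $|a|$
\begin{equation}\label{eq:moment}
\E(|w|\wedge1)^{ps}\le C\big(|a|^p+\E[U(Z)|Pw|^p]\big)^s .
\end{equation}
If $p<p_*$, there are also $\tau>0$ and $\theta<1$ such that the process started from $(0,x)$ satisfies
\begin{equation}\label{eq:transient}
\E(|w_{j\tau}|\wedge1)^{ps}\le C(1+|x|^2)(\theta^j+|a|^{ps}),\qquad j\ge0.
\end{equation}
\end{proposition}
\begin{proof}
For any $\varepsilon>0$ we can choose $T$ and $P$ so that
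\[
\E_z[U(Z_T)|J_Tw|^p]\le U(z)(\varepsilon|w|^p+C|Pw|^p).
\]
If $p<p_*$, this is \eqref{eq:growth} with $P=0$. In general, write $w=(1-\Pi)w+Pw+(1-P_n)\Pi w$. The first part decays like $e^{-\lambda T}$, which fixes $T$. The third is handled by \eqref{eq:high}, which fixes $n$.

Combining this with \eqref{eq:remainder} and \eqref{eq:weight}, we obtain
\[
\E_{z,w}[U(Z_T)|w_T|^p]\le U(z)\big(\tfrac14|w|^p+C|w|^{2p}+C|a|^p+C|Pw|^p\big).
\]
Fix $\delta\le1$ with $C\delta\le\frac14$, and let $d=1\wedge\delta^{-1}U(z)|w|^p$. Up to an error $CU(z)(|a|^p+|Pw|^p)$, the expectation of $d$ after time $T$ is at most $d/2$ if $d<1$, and at most $d$ in any case. So for $\tau=mT$,
\[
\E_{z,w}d_\tau\le\tfrac12d+\mathcal E\quad\text{if }d<1,\qquad
\mathcal E=C\sum_{j<m}\E_{z,w}\big[U(Z_{jT})(|a|^p+|Pw_{jT}|^p)\big].
\]

The function $\Gamma=|z|^2+|z+w|^2$ satisfies $\E_{z,w}\Gamma_\tau\le\Gamma/4+K$ for all large $\tau$, with $K$ fixed. By \eqref{eq:steer} we can fix $m$ so large that, for small $|a|$, we have $\E_{z,w}d_\tau\le1-c_0$ on $\{\Gamma\le4K\}$ for some $c_0>0$.

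Put $\Phi=d^s(1+\epsilon\Gamma)^{1-s}$. By H\"older's inequality,
\[
\E_{z,w}\Phi_\tau\le(\E_{z,w}d_\tau)^s(1+\epsilon\Gamma/4+\epsilon K)^{1-s}.
\]
This is bounded by
\[
\begin{cases}
(1+\epsilon K)^{1-s}\big(2^{-s}\Phi+\mathcal E^s(1+\epsilon\Gamma)^{1-s}\big)&\text{if }d<1,\\[2pt]
\big(\frac{1+2\epsilon K}{1+4\epsilon K}\big)^{1-s}\Phi&\text{if }d=1,\ \Gamma>4K,\\[2pt]
(1-c_0)^s(1+\epsilon K)^{1-s}\Phi&\text{if }d=1,\ \Gamma\le4K.
\end{cases}
\]
For small $\epsilon$ we conclude that $\E_{z,w}\Phi_\tau\le\theta\Phi+C\mathcal E^s(1+\Gamma)^{1-s}$ with $\theta<1$. Note that $\Phi\ge(|w|\wedge1)^{ps}$. Integrating against $\pi_a$ and using H\"older's inequality gives \eqref{eq:moment}. Iterating from $(0,x)$ with $P=0$ gives \eqref{eq:transient}.
\end{proof}

From \eqref{eq:moment} with $P=0$ and \eqref{eq:holder} we deduce
\begin{equation}\label{eq:upper}
\E[\Theta|w|^q]\le C|a|^p\qquad\text{whenever }0<p<p_*\text{ and }q\ge p .
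\end{equation}

\subsection{Spectral gap}

Let $\mathcal P^a_t$ be the Markov semigroup of \eqref{eq:spde}. As in \cite{CKB}, we write $\|\varphi\|_{\tilde d}=\sup_{x\ne y}|\varphi(x)-\varphi(y)|/\tilde d(x,y)$ for a semimetric $\tilde d$.

\begin{theorem}\label{thm:gap}
Suppose $p_*>0$. There are $\alpha,\eta,t,a_0>0$ and $\theta<1$ such that, with $\tilde d(x,y)=|x-y|^\alpha e^{\eta(|x|^2+|y|^2)}$,
\[
\|\mathcal P_t^a\varphi\|_{\tilde d}\le\theta\|\varphi\|_{\tilde d}\qquad\text{for all }|a|\le a_0 .
\]
For these $a$ the invariant measure $\mu_a$ is unique and exponentially mixing, uniformly in $a$, and $\mu_0=\gamma$.
\end{theorem}
\begin{proof}
Let $X=Z+w$ and $Y=Z+\tilde w$ start from $x\ne y$, with the same noise and $Z_0=0$. Put $v=X-Y$. By S2,
\begin{equation}\label{eq:diff}
|v_t|\le|v_s|\exp\Big(C_0\int_s^t\|X\|^2\Big),\qquad C_0=k_0^2/4 .
\end{equation}
Fix $p<p_*\wedge1$ and let $\tau$ be as in \eqref{eq:transient}. Let $J^{(j)}$ and $G^{(j)}$ be the quantities $J_T$ and $G_T$ for the interval $[jT,(j+1)T]$, and let $u_j=v_{jT}/|v_{jT}|$. By Jensen's inequality and the definition of $\Lambda$,
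\[
\E\log(|J^{(j)}u_j|+\varepsilon)\le p^{-1}\log(Ce^{-cT}+\varepsilon^p)\le-2
\]
for all $j$, once $T\in\tau\mathbb N$ is large and $\varepsilon\in(0,1)$ is small. Define
\[
\ell_j=\log\big(\varepsilon\vee|v_{(j+1)T}|/|v_{jT}|\big).
\]
If $v_{jT}=0$, set $\ell_j=\log\varepsilon$ and take any fixed unit vector for $u_j$.

On each interval, $v=Jv_{jT}+\cB(w+\tilde w,v)$. By \eqref{eq:duhamel}, it follows that $\ell_j\le\log(|J^{(j)}u_j|+\varepsilon)$ on the event
\[
O_j=\big\{C_T(G^{(j)})^3(|w_{jT}|+|\tilde w_{jT}|+|a|)\le\varepsilon\big\}.
\]
Using \eqref{eq:diff} off $O_j$, then \eqref{eq:exp} and the Cauchy--Schwarz inequality, we get
\begin{equation}\label{eq:block}
\E\ell_j\le-2+C\,\mathbb P(O_j^c)^{1/2}(1+e^{-cj}|x|^2).
\end{equation}

Let $\upsilon=4C_0$ and $b=|x|^2+|y|^2$, and set
\[
S=\sum_{j<n}\ell_j+\upsilon\big(|X_{nT}|^2+|Y_{nT}|^2-b\big).
\]
For $\alpha_0=\eta_0/3\upsilon$ and large $n$, the bounds \eqref{eq:diff} and \eqref{eq:exp} with H\"older's inequality give
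\[
\E e^{\alpha_0S}\le C\exp\big(\alpha_0(Cn-C_0b)\big).
\]
This is at most $\frac12$ if $b\ge C_1n$, where $C_1$ does not depend on $n$. In that case $\E e^{\alpha S}\le2^{-\alpha/\alpha_0}$ for all $\alpha\le\alpha_0$.

Suppose instead $b\le C_1n$. Take $n$ large and then $a_0$ small. By \eqref{eq:transient} and \eqref{eq:block}, $\E\ell_j\le-1$ for $\sqrt n\le j<n$. By \eqref{eq:diff}, the earlier terms contribute at most $C_0|x|^2+C\sqrt n$. Therefore
\[
\E S\le C_0|x|^2+C\sqrt n-n-2C_0b\le-1 .
\]
Moreover, $S$ is bounded below and $\E e^{\alpha_0S}$ is bounded above, uniformly in these $x,y$. Hence $\E e^{\alpha S}\le1-\alpha+C_n\alpha^2$ for small $\alpha$.

In both cases $\E e^{\alpha S}\le\theta<1$ for a fixed small $\alpha$. With $\eta=\alpha\upsilon$ and $t=nT$, this gives $\E\tilde d(X_t,Y_t)\le\theta\tilde d(x,y)$, which proves the gap. Uniqueness and mixing follow because $\tilde d(x,\cdot)$ is integrable against every invariant measure, uniformly in $a$. Finally, $\gamma$ is invariant for $a=0$.
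\end{proof}

\subsection{Linear and higher order response}

\begin{theorem}\label{thm:taylor}
Let $0<p<p_*$ and $k=\lceil p\rceil-1$. Let $\varphi\in C^{k+1}(\cH)$ have derivatives of polynomial growth. Then for every $f\in\cH$ there are $c_1,\dots,c_k$ such that
\[
\scp{\varphi,\mu_a}=\scp{\varphi,\mu_0}+c_1a+\dots+c_ka^k+O(|a|^p).
\]
If $p>1$, then $c_1=\int_0^\infty\E[D\varphi(Z_t)J_tf]\,dt$ with $Z$ stationary.
\end{theorem}
\begin{proof}
Call a measurable function $F(z,w)$ a \emph{form of degree $j$} if it is a homogeneous polynomial of degree $j$ in $w$ and $|F|\le Ce^{\kappa|z|}|w|^j$ for some $C,\kappa$. Expand $\varphi(Z+w)$ in $w$ and bound the remainder by \eqref{eq:upper}. It then suffices to show that $a^i\scp{F,\pi_a}$ is a polynomial in $a$ up to $O(|a|^p)$, for every $i\ge0$ and every form $F$.

If $j=0$, then $\scp{F,\pi_a}$ does not depend on $a$. If $i+j>k$, the term is $O(|a|^p)$ by \eqref{eq:upper}. In the remaining case $1\le j<p_*$, so by \eqref{eq:growth} the sum $\hat F=\sum_{n\ge0}\cL_nF$ is a form of degree $j$. Since $F=\hat F-\cL_1\hat F$, stationarity gives
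\[
\scp{F,\pi_a}=\E\big[\hat F(Z_1,w_1)-\hat F(Z_1,J_1w_0)\big].
\]
Substitute \eqref{eq:duhamel} into itself $k$ times. This writes $w_1$ as $J_1w_0+a\xi_1$, plus finitely many terms homogeneous of degree at least two in $(w_0,a)$, plus a remainder bounded by
\[
CG_1^c(1+|w_0|)^c(|w_0|+|a|)^{k+1}.
\]
By \eqref{eq:upper}, the remainder contributes $O(|a|^p)$. Up to this error, $a^i\scp{F,\pi_a}$ is thus a finite sum of terms $a^{i'}\scp{F',\pi_a}$, where $F'$ is a form of degree $j'$ independent of $a$. For each of them either $i'+j'>i+j$, or $i'+j'=i+j$ and $j'<j$. The procedure therefore terminates.

For $F=D\varphi(z)w$, the only term of first order is $a\,\E\hat F(Z_1,\xi_1)$. By stationarity of $Z$ it equals the stated expression for $c_1a$.
\end{proof}

\subsection{Fractional response}

Not every forcing triggers bursts: if $f\in\cK$, then $Z+aA^{-1}f$ may be an exact solution. We therefore need a non-degeneracy condition. Let $\cF\subset\cH$ be a closed subspace of admissible forcings. Below, $B$ and $\scp{\cdot,\cdot}$ are extended bilinearly to complex vectors.

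\paragraph{Assumption N}
The generalised eigenvectors of $A$ span a dense subspace. For every eigenvector $\ell$ of $A^*$ orthogonal to $\cK$, with eigenvalue $\omega$, there are $f\in\cF$ and a loop $\zeta$ such that
\[
\Big\langle B\Big(\int e^{\omega s}\zeta_s\,ds,\ A^{-1}f\Big),\ell\Big\rangle\ne0 .
\]

\begin{theorem}\label{thm:sharp}
Suppose Assumptions S and N hold and $0<p_*<\infty$. There is a closed subspace $\cD\subsetneq\cF$ such that for every $f\in\cF\setminus\cD$ there is a finite rank projection $P=\Pi P_n$ with the following property. If $q\ge p_*$ and $\varphi$ is a measurable function with $c(|Px|\wedge1)^q\le\varphi(x)\le C|\Pi x|^q$, then $\scp{\varphi,\mu_0}=0$ and
\[
\lim_{a\to0}\frac{\log\scp{\varphi,\mu_a}}{\log|a|}=p_* .
\]
\end{theorem}
\begin{proof}
\emph{Step 1: the exceptional subspace.} By Lemma~\ref{lem:compact} there are $p_n\downarrow p_*$ such that $U^{-1}\Psi_{p_n}$ converges uniformly on $\cH_0\times\mathbb B$. Since $\Lambda(p_*)=0$, the limit defines $\Psi_*\in\cC_{p_*}$ with $\|\Psi_*\|_U=1$ and $\cL_t\Psi_*=\Psi_*$. Its null spaces satisfy \eqref{eq:null}. Let $N$ be the one at $z=0$.

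The space $N$ is invariant under $e^{-tA}$, by \eqref{eq:null} along the zero path. It contains $\cK$, because $J_t$ decays exponentially there. It is not all of $\cH$. Otherwise \eqref{eq:null} and the density of the range of $J_1$ would give $\Psi_*(z,\cdot)=0$ at the endpoint of every controlled path from $0$, that is, for all $z$.

The resolvent set of $A^*$ is connected, so the Riesz projections of $A^*$ preserve the complexification of $N^\perp$. By Assumption N they do not all vanish on it. Hence it contains an eigenvector $\ell$ of $A^*$, and $\ell\perp\cK$.

For $f\in\cF$ and a loop $\zeta$ on $[0,S]$, let $h=A^{-1}f$ and let $y$ solve
\[
y'+Ay+2B(\zeta,y)=f,\qquad y_0=h .
\]
Put $D(f,\zeta)=y_S-h$, and define
\[
\cD=\{f\in\cF: D(f,\zeta)\in N\text{ for all loops }\zeta\}.
\]
This is a closed subspace. As $\varepsilon\to0$,
\[
\varepsilon^{-1}\scp{D(f,\varepsilon\zeta),\ell}\to-2e^{-\omega S}\Big\langle B\Big(\int_0^Se^{\omega s}\zeta_s\,ds,h\Big),\ell\Big\rangle ,
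\]
so $\cD\ne\cF$ by Assumption N.

Fix $f\notin\cD$ and a loop with $\Psi_*(0,D(f,\zeta))>0$. For all large $n$ the same inequality holds for $\Psi_{p_n}$. Fix such a $p=p_n$ and write $\Psi=\Psi_p$.

\emph{Step 2: separating two solutions.} For $T_0>1$ let $T_1=T_0+S$ and $\tilde Z_t=Z_t+\zeta_{t-T_0}$, with $\zeta$ extended by zero. Let $\tilde w$ solve \eqref{eq:w} along $\tilde Z$ with $\tilde w_0=w_0$. By Girsanov's theorem, $(\tilde Z,\tilde w)$ is stationary with law $\pi_a$ under a measure $\rho\,d\mathbb P$, where $\rho>0$ depends only on the noise up to time $T_1$.

By \eqref{eq:upper} there is $R$ such that $|Z_0|\le R$ and $|w_0|\le R|a|$ with probability at least $\frac12$. Let $E$ be the event that these two bounds hold, that \eqref{eq:steer} holds up to time $T_1$, and that $\rho\ge\varepsilon'$.

On $E$, by \eqref{eq:remainder}, $w/a$ and $\tilde w/a$ are within $O(|a|)$ of the solutions of the linearised equations with source $f$ and initial value $w_0/a$. At time $1$ these two solutions agree and are bounded by a constant independent of $T_0$. If $Z$ vanished on $[1,T_1]$, they would be within $Ce^{-\lambda T_0}$ of $h$ at time $T_0$. Their difference at time $T_1$ would then be within $Ce^{-\lambda T_0}$ of $D(f,\zeta)$. By \eqref{eq:path}, the true path $Z$ changes this difference by at most $C_{T_0}\varepsilon$.

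Choose $T_0$ large, then $\varepsilon$ small. The continuity of $\Psi$ gives, for small $|a|$,
\[
\Psi(Z_{T_1},\tilde w_{T_1}-w_{T_1})\ge c|a|^p\quad\text{on }E .
\]
For small $\varepsilon'$, the probability of $E$ is bounded below uniformly in $a$.

\emph{Step 3: amplification.} Since $\Lambda(p)>0$, we can fix $T\ge1$ with $e^{\Lambda(p)T}\ge2^{p+1}$. Put $t_j=T_1+jT$ and
\[
m_j=\E[\Psi(Z_{t_j},\tilde w_{t_j}-w_{t_j});E],\qquad M=\E[U(Z)|w|^{2p}].
\]
Step 2 gives $m_0\ge c|a|^p$. After time $T_1$ we have $\tilde Z=Z$. On $E$, expectations of nonnegative functions of $(Z_{t_j},\tilde w_{t_j})$ are at most $1/\varepsilon'$ times their stationary values. In particular, $m_j$ is bounded in $j$.

The terms $a\xi$ cancel in $\tilde w-w$. So over each interval $[t_j,t_{j+1}]$ this difference evolves by $J$, up to two remainders bounded by \eqref{eq:remainder}. The eigenvalue equation, the inequality $\Psi(z,x+y)\le2^p(\Psi(z,x)+\Psi(z,y))$ and \eqref{eq:weight} give
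\[
2m_j\le m_{j+1}+C_1(M+|a|^{2p}).
\]
If $m_0>C_1(M+|a|^{2p})$, then $m_j$ would grow like $2^j$, which is impossible. Hence $M\ge c|a|^p$ for all small $|a|$.

\emph{Step 4: conclusion.} Use \eqref{eq:holder} with $r\downarrow1$ and let $p=p_n\downarrow p_*$. This gives
\[
\E(|w|\wedge1)^{2p_*}\ge|a|^{p_*+o(1)}.
\]
Let $P$ be the projection of Proposition~\ref{prop:moment} for the exponent $2p_*$, and put $m(q)=\E(|Pw|\wedge1)^q$. Applying \eqref{eq:moment} with $s\uparrow1$, and then \eqref{eq:holder}, we find $m(2p_*)\ge|a|^{p_*+o(1)}$.

On the other hand, \eqref{eq:upper} gives $m(q)\le\E|w|^q\le|a|^{p_*-o(1)}$ for $q\ge p_*$. The function $m$ is decreasing, so the lower bound extends to $p_*\le q\le2p_*$. It is also log-convex, so interpolation between $p_*$ and $q$ extends the lower bound to $q>2p_*$. Since $PX=Pw$ and $\Pi X=\Pi w$, the theorem follows.
\end{proof}

\begin{remark}\label{rem:failure}
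For an integer $j\ge p_*/2$, the theorem applies to $\varphi=|Px|^{2j}/(1+|Px|^{2j})$. This observable depends on finitely many modes and has bounded derivatives of all orders. If $p_*<1$, its average is not differentiable at $a=0$, nor H\"older of any order above $p_*$. More generally, since $\varphi\ge0$, its average has no Taylor expansion of order above $p_*$ unless $p_*$ is an even integer. If $p_*\le2$, the theorem also applies to $|\Pi x|^2$, which is the eddy energy when $\cK$ consists of the zonal flows. In the examples below $\cF$ is the closed span of Fourier modes, so $f$ can be chosen to be a single mode.
\end{remark}

\section{Stochastic Navier--Stokes equations}\label{sec:NS}

\subsection{Mathematical set up}

On the torus $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ consider
\begin{equation}\label{eq:NS}
du+(u\cdot\nabla u+\nabla\mathsf p-\nu\Delta u)\,dt=(g+af)\,dt+\sigma\,dW,\qquad\operatorname{div}u=0 .
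\end{equation}
The noise $W$ is a finite linear combination of real Fourier modes with independent Brownian coefficients, and $g$ lies in the span $\cH_0$ of these modes. We assume that the forced wave vectors are \emph{collinear or of equal length}.

Let $\cH$ be the space of divergence free, mean zero $L^2$ fields. Put $A=-\nu\Delta$ and $\|u\|^2=\nu|\nabla u|^2$, and let $B$ be the symmetrised, Leray projected advection term. Ladyzhenskaya's inequality gives S2. The bound in S3 follows from $|\scp{B(u,u),z}|\le\|\nabla z\|_\infty|u|^2$. If the forced wave vectors are collinear, let $\cK$ be the span of all modes on their line. Otherwise let $\cK=\cH_0$. In both cases S4 holds.

We use two results from the literature.
\begin{itemize}
\item[(I)] (Meshalkin and Sinai \cite{MS}, Yudovich \cite{Yu}.) Let $0<\alpha<1$. If $R/\nu$ is large, the linearisation about the flow with streamfunction $R\cos y$ has a positive eigenvalue with an eigenfunction $e^{i\alpha x}\theta(y)$, where $\theta$ is $2\pi$-periodic.
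\item[(II)] (Liu, Liu and Shi \cite[Theorem~A(ii)]{LLS}.) Fix a nonzero noise as above whose wave vectors have a common length greater than one, and let $g=0$, $a=0$. Then \eqref{eq:NS} has at least two invariant measures for all small $\nu$.
\end{itemize}
Result (II) enters only in part (2) of the next theorem.

\subsection{Linear and fractional response}

\begin{theorem}\label{thm:NS}
Equation \eqref{eq:NS} satisfies Assumptions S and N with $\cF=\cH$, so Theorems~\ref{thm:gap}, \ref{thm:taylor} and~\ref{thm:sharp} apply. Moreover:
\begin{enumerate}
\item If all forced wave vectors have length one, then $p_*=\infty$ for all $\nu,g,\sigma$.
\item If they have a common length greater than one, $g=0$ and $\sigma$ is fixed, then $\nu\mapsto p_*\in[0,\infty]$ is continuous, vanishes for small $\nu$, and tends to infinity as $\nu\to\infty$. It thus takes every value in $(0,\infty)$.
\item If $(0,m)$ is forced for some $m\ge2$, then $p_*<\infty$ for all $\nu,g,\sigma$. For each $\nu$, every value in $(0,\infty)$ is attained by some $(g,\sigma)$.
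\end{enumerate}
In case (2) there is therefore a nonempty open set of viscosities for which \eqref{eq:NS} has a spectral gap, uniformly in small $a$, and linear response fails for generic $f$.
\end{theorem}
\begin{proof}
We check Assumption N. An eigenvector $\ell\perp\cK$ has a streamfunction $\theta$ which is a trigonometric polynomial. Some wave vector of $\theta$ is not parallel to some forced wave vector $k$. Among the wave vectors of $\theta$ not parallel to this $k$, choose $j$ with $|j\cdot k|$ maximal, and choose the sign of $k$ so that $j\cdot k\ge0$. Then $\hat\theta(j+2k)=0$.

Let $z$ be a forced mode with wave vector $\pm k$ and streamfunction $\psi$, and let $h$ have streamfunction $\phi$. Writing $\{\psi,\phi\}=\nabla^\perp\psi\cdot\nabla\phi$, we have
\[
\scp{2B(z,h),\ell}=-\int\theta\,\{\psi,(\Delta+|k|^2)\phi\}.
\]
For $\phi=e^{-i(j+k)\cdot x}$ this is a nonzero multiple of
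\[
(|j|^2+2j\cdot k)(j\cdot k^\perp)\,\hat\theta(j)\ne0 .
\]
It remains to take the loop $\chi(s)z$, with $\chi\ge0$ a nonzero test function, and to let $f$ be the real or the imaginary part of $Ah$.

(1) We use the classical quadratic form $I(y)=|\nabla y|^2-|y|^2$, as in \cite{Ma}. It is conserved by the Euler flow, and the lowest shell is its kernel. Hence it is conserved by the linearised advection along $Z$, and $y_t=J_tw$ satisfies $\frac d{dt}I(y)\le-4\nu I(y)$. Also $I(y_s)\le CG_1^2|w|^2$ for some $s\le1$, by the energy estimate. So the component of $y_t$ outside the lowest shell is at most $CG_1e^{-2\nu t}|w|$. This component forces the lowest shell linearly, with a coefficient bounded by $C|Z|$. Therefore
\[
|y_t|\le CG_1e^{-\nu t}\Big(1+\int_0^\infty e^{-\nu s}|Z_s|\,ds\Big)|w| ,
\]
which gives $\Lambda(p)\le-\nu p$ for all $p$.

(2) The scaling $u(t)=\nu\tilde u(\nu t)$ turns $(\nu,\sigma)$ into $(1,\sigma\nu^{-3/2})$ and preserves $p_*$. Continuity and the limit $\nu\to\infty$ thus follow from Proposition~\ref{prop:exponent}. For small $\nu$, (II) and Theorem~\ref{thm:gap} force $p_*=0$.

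(3) By (I) with $\alpha=1/m$ and a rescaling, a large multiple of the forced mode $(0,m)$ is unstable. Apply Proposition~\ref{prop:exponent}(4).
\end{proof}

\section{Stochastic two--layer quasi--geostrophic model}\label{sec:QG}

\subsection{Mathematical set up}

We take the model of \cite{CKB} on $\mathbb T^2$, with the perturbation on the bottom layer:
\begin{equation}\label{eq:QG}
\begin{aligned}
dq_1+\{\psi_1,q_1+\beta y\}\,dt&=(\nu\Delta^2\psi_1+g)\,dt+\sigma\,dW,\\
\partial_tq_2+\{\psi_2,q_2+\beta y\}&=\nu\Delta^2\psi_2-r\Delta\psi_2+af .
\end{aligned}
\end{equation}
Here $q_1=\Delta\psi_1+F_1(\psi_2-\psi_1)$ and $q_2=\Delta\psi_2+F_2(\psi_1-\psi_2)$, and all fields have mean zero. The constants $\nu,r,F_i$ and the layer depths $h_i$ are positive, with $h_1F_1=h_2F_2$. The noise models a zonal wind stress:
\[
W=\sum_{m\in\mathcal M}b_m\cos(my)W_m .
\]
The set $\mathcal M$ of positive integers is finite, $b_m\ne0$, and the $W_m$ are independent Brownian motions. The mean force $g$ lies in the span of the same modes.

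Let $\cH=H^{-1}\times H^{-1}$ with the energy product $\scp{q,\tilde q}=-\sum_ih_i\int q_i\tilde\psi_i$. Put
\[
\|q\|^2=\nu\sum_ih_i\int(\Delta\psi_i)^2+rh_2\int|\nabla\psi_2|^2,\qquad A_1q=\beta\partial_x\psi,\qquad B(q,q)=(\{\psi_i,q_i\})_{i=1,2}.
\]
Condition S1 is clear. Two integrations by parts show that
\[
|\scp{B(q,q),\tilde q}|\le C\int|\nabla\psi|^2|\nabla^2\tilde\psi|+C\int|\psi||\nabla\psi||\nabla\tilde\psi| ,
\]
which gives the bounds in S2 and S3. If $q=(\cos my,0)$, then $\psi_2\ne0$, so $Aq$ has a nonzero second component. Hence $\cH_0$ is spanned by the modes $\cos(my)$, $m\in\mathcal M$, in both layers. Condition S4 holds with $\cK$ the space of zonal fields.

\subsection{Linear and fractional response}

\begin{theorem}\label{thm:QG}
Given $\nu,r,\beta,F_1,F_2$, there is $m_0$ with the following property. Suppose $\mathcal M$ has at least five elements, one of which is even and at least $m_0$. Then \eqref{eq:QG} satisfies Assumptions S and N, with $\cF$ the space of forcings on the bottom layer. The exponent $p_*$ is finite, depends continuously on $(g,\sigma)$, and takes every value in $(0,\infty)$.

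In particular, for a nonempty open set of $(g,\sigma)$ the model has a spectral gap, uniformly in small $a$, while the mean eddy energy is not differentiable at $a=0$ for generic $f\in\cF$.
\end{theorem}
\begin{proof}
\emph{Instability.} The state $\bar z$ with streamfunctions $(R\cos my,0)$ satisfies $A\bar z\in\range Q$. The change of variables $(x,y,t)\mapsto(mx,my,m^2t)$ turns it into $(R\cos y,0)$. It leaves $\nu$ unchanged and replaces $(F_i,r,\beta)$ by $(F_i/m^2,r/m^2,\beta/m^3)$.

Consider the linearisation on vorticities of the form $e^{ix/2}\theta(y)$ with $\theta\in L^2\times L^2$. Up to a bounded operator of norm $O(m^{-2})$, it is the direct sum of the linearised Navier--Stokes operator and the heat operator. Fix $R$ as in (I) with $\alpha=\frac12$. The isolated unstable eigenvalue persists for $m\ge m_0$. For even $m$, its eigenfunction is periodic on the original torus. Proposition~\ref{prop:exponent} now gives the claims about $p_*$.

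\emph{Assumption N.} In Fourier variables $A$ consists of $2\times2$ blocks whose eigenvalues tend to infinity. So its generalised eigenvectors are complete, and the eigenvectors of $A^*$ are trigonometric polynomials. Let $\ell\perp\cK$ be one of them, with eigenvalue $\omega\ne0$ and streamfunctions $(\theta_1,\theta_2)$. Choose a wave vector $(k,j)$ of $\ell$ with $|j|$ maximal. Then $k\ne0$. Assume $j\ge0$; otherwise replace $j+m$ by $j-m$ below.

Fix $m\in\mathcal M$ and put $d_m=\nu m^4+rm^2$. A path in the modes $\cos my$ is controlled exactly when $q_2'=d_m\psi_2$. For a real test function $\chi$, the choice
\[
\psi_2=\chi'\cos my,\qquad F_2\psi_1=\big(d_m\chi+(m^2+F_2)\chi'\big)\cos my
\]
therefore defines a loop $\zeta$. Choose $\chi$ with $\int e^{\omega s}\chi\,ds\ne0$. Then $\int e^{\omega s}\zeta_s\,ds$ is a nonzero multiple of the state $z$ with streamfunctions $(c_1,c_2)\cos my$, where
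\[
c_1=d_m-\omega(m^2+F_2),\qquad c_2=-\omega F_2 .
\]

Let $h$ have streamfunctions $(0,\phi)$. Then $Ah$ acts on the bottom layer only. Using $h_1F_1=h_2F_2$, we compute
\[
\scp{2B(z,h),\ell}=-h_2\int\Big(F_2c_1(\theta_1-\theta_2)\{\cos my,\phi\}+c_2\theta_2\{\cos my,(\Delta+m^2)\phi\}\Big).
\]
Take $\phi=e^{-i(kx+(j+m)y)}$. By the maximality of $|j|$, only the coefficients $\hat\theta_i=\hat\theta_i(k,j)$ contribute. The result is a nonzero multiple of
\[
\big(\nu m^4+rm^2-\omega(m^2+F_2)\big)(\hat\theta_1-\hat\theta_2)+\omega\,(k^2+j^2+2|j|m)\,\hat\theta_2 .
\]
This is a polynomial in $m$ of degree at most four. If $\hat\theta_1\ne\hat\theta_2$, its leading coefficient is nonzero. Otherwise $\hat\theta_2\ne0$, and it has no positive root. So it does not vanish for at least one $m\in\mathcal M$, and the real or the imaginary part of $Ah$ is the required forcing.

The last assertion follows from Theorems~\ref{thm:gap} and~\ref{thm:sharp} on the set $\{0<p_*<1\}$.
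\end{proof}

\end{document}
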